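# Disjoint connected dominating sets in k-connected graphs: the optimal order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $k$-connected graph of maximum degree $\Delta$ has $\Omega(k/\log\Delta)$ pairwise disjoint connected dominating sets. This is optimal up to the constant. The best previous bound for $n$-vertex graphs was $\Omega(k/\log^2 n)$, and it was open whether $\Omega(k/\log n)$ holds. The method also proves Thomassen's spanning bipartite subgraph conjecture and Lovász's path removal conjecture for $k$-connected graphs of maximum degree at most $e^{ck}$. The main tool is a Kadison–Singer-type theorem for multilinear matrix polynomials.

## 1. Introduction

A *connected dominating set* (CDS) of a graph $G=(V,E)$ is a set that induces a connected subgraph and contains a neighbour of every vertex outside it. Every CDS meets every vertex cut. Disjoint CDSs are therefore the analogue, for vertex connectivity, of edge-disjoint spanning trees.

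### Previous results

Censor-Hillel, Ghaffari and Kuhn [3] showed that every $k$-connected $n$-vertex graph has $\Omega(k/\log^5 n)$ disjoint CDSs. For all $k\le n/4$ they gave examples with only $O(1+k/\log n)$. Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [2] improved the lower bound to $\Omega(k/\log^2 n)$.

Draganić and Krivelevich [6] asked whether $\Omega(k/\log n)$ is achievable. They also found $(1-o(1))d/\log d$ disjoint CDSs in $d$-regular spectral expanders.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that every $k$-connected graph of maximum degree $\Delta\ge2$ has at least $ck/\log\Delta$ pairwise disjoint connected dominating sets.

Since $\Delta<n$, this answers the question. The examples of [3] show that the order is optimal. The bound does not depend on $n$, so up to a constant factor it also extends the theorem of [6] to all $d$-regular $d$-connected graphs.

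**Theorem 2.** There are absolute constants $c,C>0$ such that every $k$-connected graph $G$ of maximum degree $\Delta\ge 2$ with $k\ge C\log\Delta$ has

- (a) a vertex partition into two parts, each inducing a $\lceil ck\rceil$-connected subgraph, such that every vertex has at least $ck$ neighbours in each part;
- (b) a spanning bipartite $\lceil ck\rceil$-connected subgraph.

Thomassen [16] conjectured that sufficiently large connectivity, depending only on $\ell$, forces a spanning bipartite $\ell$-connected subgraph. After work of Delcourt and Ferber, of Yuster, and of Gutin, Hao and Zhou (see [10]), the best result is due to Christoph, Hunter and Sudakov [5]. They obtain the conclusion of (b) when $k=\omega(\log n)$.

**Corollary 3.** There are absolute constants $c,C>0$ such that the following hold for every $k$-connected graph $G$ of maximum degree $\Delta\ge2$.

- (a) For every root, $G$ has at least $ck/\log\Delta$ independent spanning trees. That is, for each vertex, its paths to the root in these trees are internally disjoint.
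- (b) If $k\ge C(\ell+\log\Delta)$, then any two vertices are joined by a path $P$ such that $G-V(P)$ is $\ell$-connected.

Zehavi and Itai [17] conjectured that $k$ independent spanning trees always exist. The best general bound was $\Omega(k/\log^2n)$ [2]. Part (b), with a connectivity bound depending only on $\ell$, is Lovász's path removal conjecture [13]. We do not settle these three conjectures in general.

### Method

We start from the idea that Girão, Norin, Tamitegama and Tan [9] use to find dominating clique models. They take a sparse dominating seed and merge its components through short connectors, keeping the total cost small. When one vertex could merge many components, they choose one representative neighbour for each component. Seeds and connecting paths also appear in [2, 3, 6].

In [9] the cost is a loss of average degree. Here we must control the cost on every vertex cut and for all seeds at once. We show that representatives can be chosen so that each serves only one vertex (Lemma 7). We then encode all the cuts of a seed in one Laplacian, in which every vertex has a small share (Lemma 8). A rounding theorem (Theorem 4) and matroid union distribute the connectors among the seeds.

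Throughout, logarithms are natural unless a base is shown, and $C$ denotes a sufficiently large absolute constant. Matrices are real, and $\preceq$ is the positive semidefinite (PSD) order.

## 2. Rounding multilinear matrix polynomials

Let $\mathcal V$ be a finite set of variables. A *literal* is an element of $\mathcal V\times\{+,-\}$. A *clause* is a possibly empty set of at most three literals on distinct variables. A *signing* is a set $\chi$ containing exactly one literal of each variable.

A *system* assigns a PSD matrix $B_P$ to each clause $P$. Put
$$L=\sum_PB_P,\qquad A_v=\sum_{P\text{ involves }v}B_P .$$
We call it an *$(\varepsilon,r)$-system* if $A_v\preceq\varepsilon L$ and $\operatorname{rank}A_v\le r$ for every $v$. Systems on the same variables can be combined by direct sums. This takes the maximum of the parameters $\varepsilon$ and adds the ranks at each variable.

**Theorem 4.** There is an absolute constant $c_0>0$ with the following property. Let $r\ge2$, $0<\delta\le1$ and $0<\varepsilon\log r\le c_0\delta^4$. Then every $(\varepsilon,r)$-system has a signing $\chi$ with
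$$\sum_{P\subseteq\chi}2^{|P|}B_P\succeq(1-\delta)L .$$

For clauses of size one this is a statement of Kadison–Singer type. The rank-one signing theorem is due to Marcus, Spielman and Srivastava [14]. Kathuria [12] proved a rank-$r$ signing theorem with the sharper error $O(\sqrt{\varepsilon\log r})$. The new feature here is that products of variables are allowed. Our proof uses a resolvent barrier, an idea going back to [1], and local descent, in the spirit of [7, 11, 12].

We need one expansion. Let $q\ge1$ be an integer and let $Y\ne0$ be PSD. Write $\|Y\|_q=(\operatorname{tr}Y^q)^{1/q}$ and $\rho=Y^q/\operatorname{tr}Y^q$. For small symmetric $E$,
$$\Big(\operatorname{tr}\big[(Y(I+E)^{-1})^q\big]\Big)^{1/q}=\|Y\|_q\Big(1-\operatorname{tr}\rho E+\omega(E)+O(\|E\|^3)\Big), \tag{1}$$
where $\omega$ is a quadratic form with $\omega(E)\le q\operatorname{tr}\rho E^2$.

To see this, substitute $(I+E)^{-1}=I-E+E^2-\cdots$. The linear term of the trace is $-q\operatorname{tr}Y^qE$. The quadratic term is $q\operatorname{tr}Y^qE^2$ plus $\binom q2$ terms of the form $\operatorname{tr}Y^iEY^{q-i}E$. Each of these is at most $\operatorname{tr}Y^qE^2$, by weighted AM–GM in an eigenbasis of $Y$. Concavity of the $q$th root now gives (1).

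**Proof of Theorem 4.** Restrict to the range of $L$ and conjugate, so that $L=I$. Discard the variables with $A_v=0$. Set
$$\eta=\delta/10,\quad \beta=1-\eta,\quad q=\lceil\log_2r\rceil,\quad K=\eta^2/(2\varepsilon),\quad b=2(1+\eta)^2 .$$
Choose $p\ge1$ with $|\mathcal V|\le(1+\eta)^p$.

*Step 1: an extremal weighting.* Give each literal $j$ a weight $a_j\ge0$. Put $a^P=\prod_{j\in P}a_j$ and
$$M=M(a)=\sum_Pa^PB_P-(1-\eta)I .$$
When $M\succeq0$, define
$$\ell_v=\sup_{\xi>0}\big\|A_v^{1/2}(M+\xi I)^{-1}A_v^{1/2}\big\|_q,\qquad \sigma_v=a_{v,+}^\beta+a_{v,-}^\beta,\qquad g_v=\sigma_v(1+K\ell_v),$$
with $0\cdot\infty=0$. Each $g_v$ is a supremum of continuous functions, so it is lower semicontinuous.

For $U\subseteq\mathcal V$, call $(U,a)$ *feasible* if

- $M(a)\succeq0$ and $\Phi_U(a):=\sum_{v\in U}g_v^p\le b^p$;
- every $v\notin U$ satisfies $a_{v,+}a_{v,-}=0$ and $\sigma_v\le b$.

At $a\equiv1$ we have $M=\eta I$, so $\ell_v\le2\varepsilon/\eta$ and $g_v\le2(1+\eta)$. Thus $(\mathcal V,\mathbf 1)$ is feasible. Every feasible pair satisfies
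$$a_j\le b^{1/\beta}\le2e^{3\eta}<3\quad\text{for all }j. \tag{2}$$
Choose a feasible pair with $|U|$ minimum and, subject to this, with $\Phi_U(a)$ minimum. The second minimum exists by compactness and lower semicontinuity.

If $U=\emptyset$, take a signing $\chi$ containing all literals of positive weight. By (2) and $M\succeq0$,
$$\sum_{P\subseteq\chi}2^{|P|}B_P\succeq e^{-9\eta}(1-\eta)I\succeq(1-\delta)I,$$
as required. We therefore suppose that $N=|U|\ge1$ and derive a contradiction.

*Step 2: perturbation.* Let $J=U\times\{+,-\}$. Every $a_j$ with $j\in J$ is positive, since otherwise its variable could be removed from $U$. Hence for $v\in U$ we have $\ell_v<\infty$, which forces $\operatorname{range}A_v\subseteq\operatorname{range}M$. Changing the weights in $J$ thus changes $M$ only on its range. From now on we work on this range, where $M$ is positive definite.

For $v\in U$ let $Y_v=M^{-1/2}A_vM^{-1/2}$, so that $\ell_v=\|Y_v\|_q$. For distinct $j,j'\in J$ let
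$$Z_j=\sum_{P\ni j}a^PM^{-1/2}B_PM^{-1/2},\qquad Z_{jj'}=\sum_{P\ni j,j'}a^PM^{-1/2}B_PM^{-1/2}.$$
Write $j\in v$ when $j$ is a literal of $v$. In that case (2) gives $Z_j\preceq9a_jY_v$, and $a_j\ell_v\le3^\eta\sigma_v\ell_v\le 3^\eta b/K\le3/K$. Clauses have at most three literals, so
$$0\preceq Z_j\preceq\theta I,\qquad \sum_{j'\ne j}Z_{jj'}\preceq2Z_j,\qquad\text{where }\theta=\frac{27}{K}=\frac{54\varepsilon}{\eta^2}. \tag{3}$$

Fix $x\in\mathbb R^J$ and replace each $a_j$ with $j\in J$ by $a_j(1+sx_j)$. Then
$$M^{-1/2}M(s)M^{-1/2}=I+sH+s^2H_2+O(s^3),$$
where $H=\sum_jx_jZ_j$ and $H_2=\frac12\sum_{j\ne j'}x_jx_{j'}Z_{jj'}$. Put
$$w_j=\frac{\beta a_j^\beta}{\sigma_v}\quad(j\in v),\qquad R_v=\frac{K\ell_v}{1+K\ell_v}\cdot\frac{Y_v^q}{\operatorname{tr}Y_v^q}.$$
Then $R_v\succeq0$ and $\operatorname{tr}R_v\le1$. By (1) and concavity of the logarithm,
$$\log g_v(s)=\log g_v+s\,\alpha_v(x)+s^2\mu_v(x)+O(s^3),$$
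where
$$\alpha_v(x)=\sum_{j\in v}w_jx_j-\operatorname{tr}R_vH,\qquad \mu_v(x)\le-\frac\eta2\sum_{j\in v}w_jx_j^2+q\operatorname{tr}R_vH^2-\operatorname{tr}R_vH_2 .$$

Set $\tau_v=g_v^p$, $T_j=\tau_vw_j>0$ for $j\in v$, and $\Lambda=\sum_{v\in U}\tau_vR_v$. Equip $\mathbb R^J$ with the Euclidean norm $|x|^2=\sum_jT_jx_j^2$. Define the quadratic forms
$$F_1(x)=\operatorname{tr}\Lambda H^2,\qquad F_2(x)=\operatorname{tr}\Lambda H_2,$$
and identify them with self-adjoint operators for this norm.

For every $x$, the function $\Phi_U$ has a local minimum at $s=0$. The first derivative gives $\sum_v\tau_v\alpha_v(x)=0$ for all $x$, that is,
$$\operatorname{tr}\Lambda Z_j=T_j\qquad(j\in J). \tag{4}$$
The second derivative gives
$$\frac\eta2|x|^2\le qF_1(x)-F_2(x)\qquad\text{whenever }\alpha_v(x)=0\text{ for all }v\in U. \tag{5}$$

*Step 3: taking traces.* The form $F_1$ is PSD. By (3) and (4),
$$\operatorname{tr}F_1=\sum_j\frac{\operatorname{tr}\Lambda Z_j^2}{T_j}\le2N\theta,\qquad |F_2(x)|\le\frac12\sum_jx_j^2\sum_{j'\ne j}\operatorname{tr}\Lambda Z_{jj'}\le|x|^2. \tag{6}$$

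Since $|J|=2N$, there is an $N$-dimensional subspace $\mathcal K_1$ on which every $\alpha_v$ vanishes. We compare it with the $N$-dimensional subspace
$$\mathcal K_0=\Big\{x:\sum_{j\in v}T_jx_j=0\text{ for all }v\in U\Big\}.$$
Let $\Pi_0,\Pi_1$ be the orthogonal projections onto $\mathcal K_0,\mathcal K_1$.

The space $\mathcal K_0$ has an orthonormal basis in which each vector is supported on the two literals of one variable. No clause contains both of these literals, so $\operatorname{tr}F_2\Pi_0=0$.

We have $\sum_{j\in v}T_j=\beta\tau_v$, and $(\operatorname{tr}R_vH)^2\le\operatorname{tr}R_vH^2$ by Cauchy–Schwarz. So for $x\in\mathcal K_1$,
$$\operatorname{dist}(x,\mathcal K_0)^2=\sum_v\frac{\big(\sum_{j\in v}T_jx_j\big)^2}{\beta\tau_v}=\frac1\beta\sum_v\tau_v(\operatorname{tr}R_vH)^2\le2F_1(x).$$
Summing over an orthonormal basis of $\mathcal K_1$ gives $N-\operatorname{tr}\Pi_0\Pi_1\le4N\theta$. Equivalently, the Frobenius norm satisfies $\|\Pi_1-\Pi_0\|_F^2\le8N\theta$. By (6), $\|F_2\|_F^2\le2N$. Therefore
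$$|\operatorname{tr}F_2\Pi_1|=|\operatorname{tr}F_2(\Pi_1-\Pi_0)|\le4N\sqrt\theta .$$

Finally, sum (5) over an orthonormal basis of $\mathcal K_1$ and divide by $N$:
$$\eta/2\le2q\theta+4\sqrt\theta .$$
But $\theta\le q\theta=O(c_0\eta^2)$. This is a contradiction when $c_0$ is small enough. ∎

We mostly take $\delta=1/2$. The conclusion then implies
$$\sum_{P\subseteq\chi}B_P\succeq L/16. \tag{7}$$
In a direct summand whose clauses all have size one, $1/16$ improves to $1/4$.

**Corollary 5.** There is an absolute constant $c_1>0$ with the following property. Let $t$ be a power of two. Let $B_0$ and $B_{v,i}$, for $v\in\mathcal V$ and $i\in[t]$, be PSD, and put $L=B_0+\frac1t\sum_{v,i}B_{v,i}$. Suppose that $B_{v,i}\preceq\varepsilon L$ and $\operatorname{rank}B_{v,i}\le r$ for all $v,i$, where $r\ge2$ and $0<\varepsilon\log r\le c_1$. Then some map $\pi:\mathcal V\to[t]$ satisfies
$$L/2\preceq B_0+\sum_vB_{v,\pi(v)}\preceq2L .$$

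**Proof.** For $m=t,t/2,\dots,1$ we construct lists $I_v\subseteq[t]$ of size $m$, starting from $I_v=[t]$. We keep
$$L_m=B_0+\frac1m\sum_v\sum_{i\in I_v}B_{v,i}$$
between $L/2$ and $2L$.

Given lists of size $m\ge2$, split each list into pairs. Introduce a variable for each pair $\{i,i'\}$ of each list $I_v$. Give its two literals the matrices $(B_{v,i}\oplus B_{v,i'})/m$ and $(B_{v,i'}\oplus B_{v,i})/m$. Give the empty clause $B_0\oplus B_0$. This is a $(4\varepsilon/m,4r)$-system with total $L_m\oplus L_m$.

Apply Theorem 4 with $\delta_m=(4\varepsilon\log(4r)/(c_0m))^{1/4}$. It splits every list into two halves so that both resulting matrices are at least $(1-\delta_m)L_m$. Their sum is $2L_m$. Keeping the first halves therefore gives
$$(1-\delta_m)L_m\preceq L_{m/2}\preceq(1+\delta_m)L_m.$$
For small $c_1$ the geometric series $\sum_m\delta_m$ is at most $1/2$, so the required bounds persist. ∎

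In the rest of the paper, $G=(V,E)$ has maximum degree at most $\Delta$, where $\Delta\ge2$. The next statement is of a standard type (compare [8]).

**Corollary 6.** Let $t$ be a power of two. Suppose every vertex has at least $d\ge Ct\log\Delta$ neighbours in $Q\subseteq V$. Then $Q$ can be partitioned into $t$ parts so that every vertex has at least $d/(2t)$ neighbours in each part.

**Proof.** For $v\in Q$, let $B_{v,i}$ be the diagonal indicator matrix of $N(v)\times\{i\}$ on $\mathbb R^{V\times[t]}$. Apply Corollary 5 with $B_0=0$, $\varepsilon=t/d$ and $r=\Delta$. ∎

## 3. Connectors for a dominating seed

For a positive integer $\kappa$, call $W\subseteq V$ *$\kappa$-robust* if $W\setminus X$ is a CDS of $G$ whenever $|X|<\kappa$. We use three immediate facts.

- A superset of a CDS is a CDS, so a superset of a $\kappa$-robust set is $\kappa$-robust.
- If $G$ is $k$-connected, then $V$ is $k$-robust.
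- A $\kappa$-robust set induces a $(\kappa-1)$-connected graph and contains at least $\kappa-1$ neighbours of every vertex.

In this section fix a $\kappa$-robust set $W$ and a dominating set $D$. Let $W'=W\setminus D$, and let $\mathcal C$ be the set of components of $G[D]$. For $v\in W'$, let $\Gamma(v)\subseteq\mathcal C$ be the nonempty set of components adjacent to $v$, and fix some $\gamma(v)\in\Gamma(v)$.

A family of subsets of $\mathcal C$ is *$\kappa$-edge-connected* if, for every nonempty $Z\subsetneq\mathcal C$, at least $\kappa$ of its members meet both $Z$ and $\mathcal C\setminus Z$. Members are counted with multiplicity.

The next lemma is an uncrossing argument, similar in spirit to the reduction step for element connectivity in [4].

**Lemma 7.** There is a partial map $\varphi:W'\to W'$, sending each vertex of its domain to a neighbour, such that the sets
$$h_v=\Gamma(v)\cup\{\gamma(u):\varphi(u)=v\}\qquad(v\in W')$$
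form a $\kappa$-edge-connected family.

**Proof.** Fix a root in $\mathcal C$. Call $Y\subseteq\mathcal C\cup W'$ *admissible* if it meets $\mathcal C$, omits the root, and contains $\Gamma(u)$ for every $u\in Y\cap W'$.

Let $F$ be a set of ordered pairs of adjacent vertices of $W'$. Form the digraph on $\mathcal C\cup W'$ whose arcs are those of $F$ and all $(z,v)$ with $z\in\Gamma(v)$. Let $\partial Y$ be the set of out-neighbours of $Y$ outside $Y$. The function $|\partial Y|$ is submodular.

Suppose first that $F$ contains all adjacent pairs, and let $Y$ be admissible. Then deleting $\partial Y$ separates $Y$ from the root in $G[D\cup W]$. Since $D\cup W$ is $\kappa$-robust, $|\partial Y|\ge\kappa$. We may therefore choose $F$ minimal subject to $|\partial Y|\ge\kappa$ for all admissible $Y$.

Suppose that $(u,v),(u,v')\in F$ with $v\ne v'$. By minimality there is an admissible $Y$ such that $|\partial Y|=\kappa$, $v\notin Y$, and $u$ is the unique in-neighbour of $v$ in $Y$. Take $Y'$ similarly for $v'$.

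Both sets contain $u$ and hence $\Gamma(u)$. So $Y\cap Y'$ and $Y\cup Y'$ are admissible, and submodularity gives $|\partial(Y\cap Y')|\le\kappa$. The set $(Y\cap Y')\setminus\{u\}$ is also admissible. Removing $u$ deletes both $v$ and $v'$ from the boundary and adds at most $u$. The boundary then has size less than $\kappa$, a contradiction.

Thus $F$ is the graph of a partial map $\varphi$. Let $Z\subseteq\mathcal C$ be nonempty and omit the root. The set $Y=Z\cup\{u:\Gamma(u)\subseteq Z\}$ is admissible. Every $v\in\partial Y$ satisfies $\Gamma(v)\not\subseteq Z$ and $h_v\cap Z\ne\emptyset$. There are at least $\kappa$ such $v$. ∎

A *Laplacian* is the Laplacian of a graph with nonnegative edge weights. The next lemma is a Laplacian analogue of the Forster–Barthe scaling of subspaces.

**Lemma 8.** Let $(h_v)$ be a $\kappa$-edge-connected family of nonempty subsets of a finite set $\mathcal C$. There are weighted graphs on the sets $h_v$, with Laplacians $A_v$ on $\mathbb R^{\mathcal C}$, such that $L=\sum_vA_v$ satisfies
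$$x^TA_vx<\frac3\kappa\,x^TLx\qquad\text{for all }v\text{ and all nonconstant }x.$$
In particular, the union of these graphs is connected.

**Proof.** We use induction on $m=|\mathcal C|$. The case $m=1$ is trivial, so let $m\ge2$. Every element lies in at least $\kappa$ sets of size at least two. Hence
$$\sum_v(|h_v|-1)\ge\kappa m/2. \tag{8}$$

For the Laplacian $M$ of a connected graph on $\mathcal C$, let $S_v(M)$ be its Schur complement onto $h_v$:
$$x^TS_v(M)x=\min\{y^TMy:\ y=x\text{ on }h_v\}.$$
We use the following standard facts. The matrix $S_v(M)$ is the Laplacian of a connected graph on $h_v$, depends continuously on $M$, and satisfies $S_v(M)\preceq M$. Also $\operatorname{tr}(M^+S_v(M))=|h_v|-1$, where $M^+$ is the pseudoinverse. This last identity is Foster's theorem, since Schur complements preserve effective resistances.

Let $L_*$ be the Laplacian of the complete graph on $\mathcal C$, and let $\xi>0$. Map each Laplacian $X$ of trace one to $\sum_vS_v(X+\xi L_*)$, normalised to have trace one. Brouwer's theorem gives a fixed point $X$:
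$$\sum_vS_v(X+\xi L_*)=\mu X .$$
Multiply by $(X+\xi L_*)^+$ and take traces. This gives $\sum_v(|h_v|-1)\le\mu(m-1)$, so $\mu\ge\kappa/2$ by (8).

Since $S_v(X+\xi L_*)\preceq X+\xi L_*$, all these quantities stay bounded as $\xi\to0$. Pass to a convergent subsequence. We obtain Laplacians $A_v^0$ on the sets $h_v$ such that $L^0=\sum_vA_v^0$ is nonzero and $A_v^0\preceq(2/\kappa)L^0$.

Contract each component of the graph of $L^0$. The resulting family is $\kappa$-edge-connected on fewer elements, so the induction hypothesis applies. Lift each edge it provides on the image of $h_v$ to an edge of the same weight inside $h_v$. Call the resulting Laplacians $A_v^1$, and let $L^1$ be their sum.

The form $(3/\kappa)L^0-A_v^0$ is PSD with kernel $\ker L^0$. The form $(3/\kappa)L^1-A_v^1$ is positive on the nonconstant vectors of $\ker L^0$. So for small $\zeta>0$, the first form plus $\zeta$ times the second is positive definite modulo constants, for every $v$. Take $A_v=A_v^0+\zeta A_v^1$. ∎

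Apply Lemma 8 to the family from Lemma 7. Let $e$ be an edge of the weighted graph on $h_v$, and let $B_e$ be its weighted Laplacian. Call $v$ the *head* of $e$. For each end $z$ of $e$ outside $\Gamma(v)$, choose a *tail* $u$ with $\varphi(u)=v$ and $\gamma(u)=z$.

The head and the at most two tails form the *connector* $V(e)\subseteq W'$. The two ends of $e$ lie in one component of $G[D\cup V(e)]$.

A vertex $w$ lies in $V(e)$ only if the head of $e$ is $w$ or $\varphi(w)$. Also $|h_v|\le\Delta$ for every $v$. Consequently $\sum_eB_e=L$, and for every $w$,
$$\sum_{e:\,w\in V(e)}B_e\preceq\frac6\kappa L,\qquad \operatorname{rank}\sum_{e:\,w\in V(e)}B_e\le2\Delta. \tag{9}$$

We fix these data for each choice of $W$, $\kappa$ and $D$. We say that a set $R\subseteq W$ *serves* $D$ if $\sum_{e:\,V(e)\subseteq R}B_e\succeq L/16$.

## 4. A robust reservoir

Deleting the seeds could destroy the connectivity needed for the connectors. We therefore set aside a robust set before choosing the seeds.

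**Lemma 9.** Let $\kappa\ge100$ and let $W$ be $\kappa$-robust. Suppose every vertex has at least $\kappa$ neighbours in $Q\subseteq V$. Then there is a family $\mathcal D$ of at most $\Delta^9$ dominating subsets of $Q$ with the following property: if $R\subseteq W$ serves every member of $\mathcal D$, then $Q\cup R$ is $\lfloor\kappa/100\rfloor$-robust.

**Proof.** Put $s=\lfloor\kappa/100\rfloor$, and note that $s\le\Delta$. We first construct $\mathcal D$ so that every set of fewer than $s$ vertices is disjoint from some member.

Take a colouring $\psi$ of $V$ with $\Delta^2+1$ colours in which distinct vertices at distance at most two receive distinct colours. A *demand* is a tuple $(X_0,Y_1,\dots,Y_{\Delta^2})$ of colour sets with $|X_0|\le s$, $|Y_i|\ge s$ and $Y_i\cap X_0=\emptyset$. A colour set *satisfies* the demand if it avoids $X_0$ and meets every $Y_i$.

Sample the colours independently with probability $p$, where $(1-p)^s=1/(2\Delta^2)$. A given demand is satisfied with probability at least $1/(4\Delta^2)$. There are at most $2^{(\Delta^2+1)^2}$ demands. By a union bound, there are $4\Delta^2(\Delta^2+1)^2\le\Delta^9$ colour sets such that every demand is satisfied by one of them.

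For each vertex $y$, fix a neighbour $f(y)\in Q$. For each chosen colour set $S$, let $Q_S=Q\cap\psi^{-1}(S)$, and put into $\mathcal D$ the dominating set
$$D_S=Q_S\cup\{f(y):N(y)\cap Q_S=\emptyset\}.$$

Let $|X|<s$. At most $\Delta^2$ vertices $y$ have a neighbour in $X$. For each of them, $\psi(N(y)\cap Q)\setminus\psi(X)$ has at least $\kappa-s\ge s$ colours. Some chosen $S$ meets all these sets and avoids $\psi(X)$. Then $D_S\cap X=\emptyset$.

Now suppose that $R$ serves $D_S$. By (9),
$$\sum_{e:\,V(e)\subseteq R\setminus X}B_e\succeq\Big(\frac1{16}-\frac6{100}\Big)L=\frac L{400}.$$
These edges therefore form a connected graph on the components of $G[D_S]$. So $D_S$ together with their connectors is a CDS contained in $(Q\cup R)\setminus X$. ∎

**Lemma 10.** Let $G$ be $k$-connected with $k\ge C\log\Delta$. Then there is a $\lfloor k/400\rfloor$-robust set $W$ such that every vertex has at least $k/16$ neighbours outside $W$.

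**Proof.** By Corollary 6, partition $V=Q\cup Q'$ so that every vertex has at least $k/4$ neighbours in each part. Apply Lemma 9 to the robust set $V$ and the set $Q$, with $\kappa=\lfloor k/4\rfloor$. Let $\mathcal D$ be the resulting family.

Take the direct sum of the following systems on the variable set $V$.

- For each $D\in\mathcal D$, assign each matrix $B_e$ to the clause $V(e)\times\{+\}$. Matrices assigned to the same clause are added.
- For each $y\in V$, take the one-dimensional system assigning $1$ to each clause $\{(v,-)\}$ with $v\in N(y)\cap Q'$.

By (9), this is an $(O(1/k),\Delta^{12})$-system. Apply Theorem 4 with $\delta=1/2$, and let $R$ be the set of vertices signed $+$. By (7), $R$ serves every member of $\mathcal D$. Moreover, every vertex has at least $k/16$ neighbours in $Q'\setminus R$. Take $W=Q\cup R$. ∎

## 5. Proof of Theorem 1

The set $V$ is itself a CDS. By decreasing $c$, we may therefore assume that $k/\log\Delta$ exceeds any given constant.

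Take $W$ from Lemma 10 and put $\kappa=\lfloor k/400\rfloor$. Let $t$ be the largest power of two such that
$$\lambda:=\frac{\kappa}{1000\,t}\ge C\log\Delta .$$
Then $t=\Omega(k/\log\Delta)$ and $t\le\Delta$. By Corollary 6, $V\setminus W$ contains disjoint dominating sets $D_1,\dots,D_t$.

Apply Section 3 to $W$ and each $D_i$. Write $\mathcal C_i,\Gamma_i,\gamma_i,\varphi_i,A_{v,i},L_i$ for the resulting data.

**Step 1: separating heads from tails.** For each $i$, assign each $B_e$ to the clause that gives the head of $e$ the sign $+$ and its tails the sign $-$. By (9), the direct sum over $i$ is a $(6/\kappa,2\Delta^2)$-system on $W$. Theorem 4 with $\delta=1/2$ gives a signing, which we view as a partition $W=W^+\cup W^-$.

For $v\in W^+$, let $A'_{v,i}$ be the sum of the matrices $B_e$ for seed $i$ such that $e$ has head $v$ and has all its tails in $W^-$. By (7) and Lemma 8,
$$L_i':=\sum_{v\in W^+}A'_{v,i}\succeq\frac{L_i}{16},\qquad A'_{v,i}\preceq\frac3\kappa L_i\preceq\frac{48}\kappa L_i'. \tag{10}$$

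**Step 2: distributing the heads.** Work on $\mathbb R^{\mathcal C_1}\oplus\dots\oplus\mathbb R^{\mathcal C_t}\oplus\mathbb R^{W^-}$. Let $B_0$ equal $\lambda I$ on the last summand and zero elsewhere. For $v\in W^+$ and $i\in[t]$, let $B_{v,i}$ be

- $A'_{v,i}$ on the $i$th summand,
- the diagonal indicator matrix of $\{u\in W^-:\varphi_i(u)=v\}$ on the last summand, and
- zero on the other summands.

The matrix $B_0+\frac1t\sum_{v,i}B_{v,i}$ equals $L_i'/t$ on the $i$th summand. On the last summand it is diagonal with entries in $[\lambda,\lambda+1]$, because each $\varphi_i$ is a partial map. By (10), Corollary 5 applies with $\varepsilon=1/\lambda$ and $r=2\Delta$.

We obtain a partition $W^+=S_1\cup\dots\cup S_t$ such that
$$\sum_{v\in S_i}A'_{v,i}\succeq\frac{L_i}{32t}\qquad\text{for every }i, \tag{11}$$
$$|\{i:\varphi_i(u)\in S_i\}|\le\lambda+2\le2\lambda\qquad\text{for every }u\in W^-. \tag{12}$$

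**Step 3: distributing the tails.** Define a multigraph $H_i$ whose nodes are the components of $G[D_i\cup S_i]$. For each $u\in W^-$ with $\varphi_i(u)\in S_i$, add an edge labelled $u$ between the node containing $\gamma_i(u)$ and the node containing $\varphi_i(u)$. In $G$, the vertex $u$ has a neighbour in each of these nodes.

We claim that every cut of $H_i$ has at least $10\lambda$ edges. Since $D_i$ dominates, every node contains a member of $\mathcal C_i$. A cut of $H_i$ therefore splits $\mathcal C_i$ into two nonempty parts. Let $x$ be the indicator vector of one part, so that $x^TL_ix>0$. By (10) and (11), at least $\kappa/(96t)\ge10\lambda$ vertices $v\in S_i$ satisfy $x^TA'_{v,i}x>0$.

Each such $v$ is the head of an edge $e$ that crosses the split and has all its tails in $W^-$. All members of $\Gamma_i(v)$ lie on the same side of the cut as $v$. The end of $e$ on the other side is therefore $\gamma_i(u)$ for a tail $u$ with $\varphi_i(u)=v$. The edge of $H_i$ labelled $u$ crosses the cut. Different heads give different tails, which proves the claim.

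Let $r_i$ be the rank function of the graphic matroid of $H_i$ on the ground set $W^-$, where unused labels are loops. By the matroid union theorem [15, Chapter 42], these $t$ matroids have pairwise disjoint bases if and only if
$$\sum_i\big(r_i(W^-)-r_i(W^-\setminus Y)\big)\le|Y|\qquad\text{for every }Y\subseteq W^-. \tag{13}$$

Fix $Y$, and let $m_i$ be the number of components of $H_i$ after deleting the edges labelled by $Y$. The $i$th term of (13) is $m_i-1$. By the claim, $Y$ labels at least $5\lambda(m_i-1)$ edges of $H_i$. By (12), it labels at most $2\lambda|Y|$ edges over all $i$. Hence (13) holds.

So there are disjoint sets $T_1,\dots,T_t\subseteq W^-$ such that $T_i$ labels a spanning tree of $H_i$. The sets $D_i\cup S_i\cup T_i$ are $t$ pairwise disjoint connected dominating sets. ∎

## 6. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2(a).** Take $W$ from Lemma 10 and put $\kappa=\lfloor k/400\rfloor$. By Corollary 6, split $V\setminus W=Q^+\cup Q^-$ so that every vertex has at least $k/64\ge\kappa$ neighbours in each part. Lemma 9 gives families $\mathcal D^+$ and $\mathcal D^-$ for $Q^+$ and $Q^-$.

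For each sign $\sigma$ and each $D\in\mathcal D^\sigma$, assign $B_e$ to the clause $V(e)\times\{\sigma\}$. The direct sum is an $(O(1/k),\Delta^{12})$-system on $W$. Theorem 4 gives a partition $W=W^+\cup W^-$ in which $W^\sigma$ serves every member of $\mathcal D^\sigma$. The sets $V^\sigma=Q^\sigma\cup W^\sigma$ partition $V$, and both are $\lfloor\kappa/100\rfloor$-robust. ∎

**Proof of Theorem 2(b).** Suppose first that $G-X$ is bipartite for some $X$ with $|X|<k/2$. Then $G-X$ is $\lceil k/2\rceil$-connected. Each vertex of $X$ has at least $k/4$ neighbours on one side of $G-X$, and we add it to the other side. This gives a spanning bipartite $\lceil k/4\rceil$-connected subgraph.

Otherwise, let $\tilde G$ be the graph on $V\times\{+,-\}$ in which $(u,\sigma)$ is adjacent to $(v,-\sigma)$ whenever $uv\in E$. Put $k'=\lceil k/2\rceil$. Then $\tilde G$ is $k'$-connected. Indeed, let $X\subseteq V$ be the projection of a set of fewer than $k'$ vertices. The graph $G-X$ is connected and not bipartite, so its preimage in $\tilde G$ is connected. This preimage also dominates $\tilde G$.

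A connector in $\tilde G$ never contains both lifts of a vertex of $G$. This is because the tails are adjacent to the head, and therefore share one sign.

Run the proof of Lemma 10 in $\tilde G$ with two changes. Take $Q$ and $Q'$ to be the preimages of a partition of $V$ given by Corollary 6. Represent both lifts of each $v$ by the single variable $v$, which at most doubles the parameters of the system. We obtain $W_0\subseteq V$ such that

- $W=W_0\times\{+,-\}$ is $\kappa$-robust in $\tilde G$, where $\kappa=\lfloor k'/400\rfloor$;
- every vertex of $G$ has at least $k'/16$ neighbours outside $W_0$.

By Corollary 6, there is a signing $Q_1$ of $V\setminus W_0$ in which every vertex of $G$ has at least $\kappa$ neighbours of each sign. View $Q_1$ as a set of vertices of $\tilde G$. Every vertex of $\tilde G$ has at least $\kappa$ neighbours in it, so Lemma 9 applies to $W$ and $Q_1$ and gives a family $\mathcal D$.

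Each connector $V(e)\subseteq W$ is itself a clause on the variables $W_0$, and we assign $B_e$ to it. The direct sum over $\mathcal D$ is an $(O(1/k),\Delta^{12})$-system. Theorem 4 gives a signing $R$ of $W_0$ that serves every member of $\mathcal D$.

Thus $Q_1\cup R$ is a signing of $V$ that is $\lfloor\kappa/100\rfloor$-robust in $\tilde G$. The graph it induces in $\tilde G$ is isomorphic to the spanning subgraph of $G$ formed by the edges whose ends have opposite signs. ∎

**Proof of Corollary 3.** (a) For each CDS from Theorem 1, take a spanning tree of it and attach all other vertices as leaves. Every path in this tree has its interior in that CDS, so the trees are independent.

(b) The proof of Theorem 2(a) gives a partition $V=V^+\cup V^-$ into two $(\ell+3)$-robust sets. Join the two given vertices by a path $P$ with interior in $V^+$. Then $V\setminus V(P)$ contains all but at most two vertices of $V^-$. It is therefore $(\ell+1)$-robust, and so it induces an $\ell$-connected graph. ∎
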